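\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The singular set of quasiconvex minimizers]{Higher differentiability and the singular set for minimizers of quasiconvex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular set of a minimizer of a strongly quasiconvex integral with natural $p$-growth in $\R^n$ has Hausdorff dimension strictly less than $n$. The minimizer is not assumed to be Lipschitz. The proof shows that its gradient has a fractional derivative, and this holds up to the boundary under mild conditions on the domain.
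\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be bounded and open. A map $u\in W^{1,p}(\Omega;\R^N)$ is a minimizer for an integrand $F$ if
\begin{equation}\label{min}
\int_\Omega F(x,u,Du)\,dx\le\int_\Omega F(x,u+\phi,Du+D\phi)\,dx
\end{equation}
for all $\phi\in W_0^{1,p}(\Omega;\R^N)$. For vector valued maps the natural condition on $F$ is Morrey's quasiconvexity. In the model case $p=2$, $F=F(Du)$, one assumes that $F\in C^2$ and
\begin{equation}\label{model}
\int\big(F(A+D\phi)-F(A)\big)\,dx\ge\frac1L\int|D\phi|^2\,dx,\qquad |D^2F|\le L,
\end{equation}
for all matrices $A$ and all compactly supported $\phi$. Evans \cite{E} proved that a minimizer is then of class $C^1$ outside a relatively closed set $\Sigma$ of measure zero. Whether the Hausdorff dimension of $\Sigma$ is less than $n$ is a long-standing question, see \cite{M06,KM07}. To our knowledge the best result so far is that of Kristensen and Mingione \cite{KM07}, who gave a positive answer when $u$ is assumed to be Lipschitz. This is a real restriction, since even minimizers of smooth uniformly convex integrals can be unbounded \cite{SY}.

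Our main result, Theorem \ref{main}, removes the restriction: every minimizer satisfies
\[
\dim\Sigma\le n-\delta,
\]
where $\delta>0$ depends only on the structural constants. The theorem covers all $1<p<\infty$ and integrands which are H\"older continuous in $x$ and $u$. Behind it lies a gain of differentiability, Theorem \ref{diff}. In the model case this says that $Du\in W^{s,2}_{\loc}$ for some $s>0$.

We follow the scheme which Masson and Parviainen \cite{MP} used for parabolic quasiminimizers, and which has its roots in \cite{W,Ge,GG}. Hole filling turns the variational inequality into a Caccioppoli inequality, a Poincar\'e inequality turns this into a reverse inequality, and the reverse inequality improves itself. Neither an equation nor a translate of the solution is used. This suits our problem, because the difference quotient method needs convexity, and because the Euler--Lagrange system can have Lipschitz solutions which are nowhere $C^1$ \cite{MS}.

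The new point is to run this scheme over scales instead of level sets. Let $E(r)$ measure the total oscillation of $Du$ on cubes of side $r$. It splits into $E(r/m)$ and the oscillation which lives between the two scales. For a suitable fixed $m$ we show that
\[
E(r/m)\le c\,\big(E(r)-E(r/m)\big)+\tfrac12E(r).
\]
Filling this hole gives power decay of $E$.

Partial regularity was extended to general integrands in \cite{FH,GM,AF} and to $p<2$ in \cite{CFM,CM}. The Caccioppoli inequality that we use is due to Evans \cite{E}. Kristensen and Mingione \cite{KM07} combined it with Dorronsoro's theorem \cite{D} to obtain a Carleson estimate for the excess, and from this the porosity of $\Sigma$. Theirs is the closest argument to ours. Our Poincar\'e inequality is a two-scale Orlicz form of the multiscale Poincar\'e inequality from homogenization \cite{AKM}. Bounding singular sets through fractional differentiability is an idea of Mingione \cite{M03}.

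For convex integrands $F(x,u,Du)$ which are $\alpha$-H\"older in $(x,u)$, dimension bounds were proved in \cite{KM06}. They tend to $n$ as $\alpha\to0$. In Theorem \ref{indep} we show that this loss disappears when $D_\xi^2F$ is uniformly continuous in a scale invariant sense. Then $\delta$ does not depend on $\alpha$, and in the convex case $\dim\Sigma\le n-\min\{2,p\}$.

We assume that the ellipticity ratio of $F$ stays bounded for large gradients, as it does in \eqref{model}. The partial regularity theorems of \cite{AF,CFM}, and that of \cite{E} for $p>2$, do not need this. In that generality we obtain only the partial statement in Remark \ref{uncontrolled}.

\section{Preliminaries}

\subsection{Notation}
Throughout, $n\ge2$, $N\ge1$ and $1<p<\infty$. We write $Q_r(x)=x+(-r/2,r/2)^n$, and $(f)_Q$ or $(f)_{x,r}$ for a mean value over a cube. For $S\subset\R^n$ let
\[
S_r=\bigcup_{x\in S}Q_{2r}(x)
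\]
be the open $r$-neighbourhood of $S$ in the maximum norm. Separation of points is also measured in this norm. The letter $c$, and the constants implicit in $\approx$, depend only on $n$, $N$, $p$ and the structural constant $L$ below. The letter $C$ may depend on more.

\subsection{Auxiliary functions}
Fix $\mu\in[0,1]$. For $\xi,A\in\R^{N\times n}$ and $a,t\ge0$ set
\begin{gather*}
V(\xi)=(\mu^2+|\xi|^2)^{\frac{p-2}4}\xi,\qquad W(\xi)=(\mu^2+|\xi|^2)^{\frac p2},\\
B(\xi,A)=W(\xi)-W(A)-DW(A)\cdot(\xi-A),\qquad
\Phi_a(t)=\int_0^t(\mu+a+s)^{p-2}s\,ds.
\end{gather*}
The map $V$ is a homeomorphism of $\R^{N\times n}$. The function $\Phi_a$ is convex, $\Phi_a(t)\approx(\mu+a+t)^{p-2}t^2$, and for $\lambda\ge1$
\begin{equation}\label{doubling}
\lambda\Phi_a(t)\le\Phi_a(\lambda t)\le\lambda^{\max\{p,2\}}\Phi_a(t).
\end{equation}
We use the standard equivalences, see for example \cite{DE},
\begin{equation}\label{equiv}
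B(\xi,A)\approx\Phi_{|A|}(|\xi-A|)\approx|V(\xi)-V(A)|^2.
\end{equation}

\subsection{The excess}
For $u\in W^{1,p}(\Omega;\R^N)$ and $Q_r(x)\subset\Omega$ define
\[
e(x,r)=\fint_{Q_r(x)}W(Du)-W\big((Du)_{x,r}\big),\qquad H(x,r)=\fint_{Q_r(x)}(1+|Du|)^p.
\]
For every matrix $A$ we have the identity
\begin{equation}\label{pyth}
\fint_{Q_r(x)}B(Du,A)=e(x,r)+B\big((Du)_{x,r},A\big).
\end{equation}
Thus $e(x,r)$ is the minimum of the left side, attained at $A=(Du)_{x,r}$. If $Q_\rho(y)\subset Q_r(x)$, then \eqref{pyth} gives
\begin{equation}\label{mono}
e(y,\rho)+B\big((Du)_{y,\rho},(Du)_{x,r}\big)\le(r/\rho)^n\,e(x,r).
\end{equation}
Divide $Q_r(x)$ into the $m^n$ congruent cubes $Q_{r/m}(x+rz_i)$, where $z_i\in Q_1(0)$. Averaging \eqref{pyth} over them, we get the exact splitting
\begin{equation}\label{split}
\begin{split}
e(x,r)&=m^{-n}\sum_ie(x+rz_i,r/m)+d_m(x,r),\\
d_m(x,r)&=m^{-n}\sum_iB\big((Du)_{x+rz_i,r/m},(Du)_{x,r}\big)\ge0.
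\end{split}
\end{equation}

We call $x$ a Lebesgue point of $Du$ if $\fint_{Q_r(x)}|Du-A|^p\to0$ as $r\to0$ for some $A$.

\begin{lemma}\label{leb}
If $\sum_ke(x,\tau^kr)^{1/2}<\infty$ for some $\tau\in(0,1)$, then $x$ is a Lebesgue point of $Du$.
\end{lemma}
\begin{proof}
Let $A_k=(Du)_{x,\tau^kr}$. By \eqref{mono} and \eqref{equiv}, $V(A_k)$ is a Cauchy sequence, so it converges to some $V(A)$. By \eqref{pyth} and \eqref{equiv}, the mean of $\Phi_{|A|}(|Du-A|)$ over $Q_{\tau^kr}(x)$ tends to zero. Finally, $t^p\le\eps+C(\eps,A)\Phi_{|A|}(t)$ for every $\eps>0$.
\end{proof}

\subsection{Standing assumptions}
The integrand $F(x,y,\xi)$ is continuous, is differentiable in $\xi$, and satisfies $|F|\le L(1+|\xi|^p)$. Given $(x,y,A)$, put
\begin{equation}\label{G}
G(\xi)=F(x,y,A+\xi)-F(x,y,A)-D_\xi F(x,y,A)\cdot\xi.
\end{equation}
We assume the following, for all $(x,y,A)$.
\begin{itemize}
\item[(H1)] $\int G(D\phi)\ge L^{-1}\int\Phi_{|A|}(|D\phi|)$ for all $\phi\in C_c^\infty(\R^n;\R^N)$.
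\item[(H2)] $|G(\xi)|\le L\,\Phi_{|A|}(|\xi|)$ for all $\xi$.
\item[(H3)] Either $F=F(\xi)$, which we call the autonomous case, or $F\ge L^{-1}|\xi|^p$ and, for some $\alpha\in(0,1]$,
\[
|F(x,y,\xi)-F(x',y',\xi)|\le L\min\{1,|x-x'|+|y-y'|\}^\alpha(1+|\xi|^p).
\]
\end{itemize}
Condition (H1) is strong quasiconvexity, and by density it holds for $\phi\in W_0^{1,p}(Q;\R^N)$ on any cube $Q$. Condition (H2) follows from the natural bound $|D^2_\xi F|\le c(\mu+|\xi|)^{p-2}$. When we discuss the singular set, we also assume
\begin{itemize}
\item[(H4)] $\mu=1$, $D_\xi^2F$ is continuous, and $|D^2_\xi F|\le L(1+|\xi|)^{p-2}$.
\end{itemize}
From now on $u$ satisfies \eqref{min}, and $\Sigma$ is the set of points of $\Omega$ near which $u$ is not of class $C^1$.

\subsection{Known regularity results}
In the non-autonomous case there is $\gamma_0=\gamma_0(n,N,p,L)>0$ for which $Du\in L^{p+\gamma_0}_{\loc}$, see \cite{GG} and \cite[Chapter 6]{Gi}. Fix $\gamma=\min\{\alpha,\gamma_0\}$ and set
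\[
R(x,r)=r^\gamma\fint_{Q_r(x)}(1+|Du|)^{p+\gamma}.
\]
The accompanying reverse H\"older inequality states that for $Q_{2r}(x)\subset\Omega$
\begin{equation}\label{gehring}
R(x,r)\le c\,\big(r^pH(x,2r)\big)^{\gamma/p}H(x,2r).
\end{equation}
In the autonomous case we set $R=0$, and all terms containing $\gamma$ are to be omitted.

We use partial regularity in the following form, which is what the excess decay estimates of \cite{E,FH,GM,AF} give for $p\ge2$, and those of \cite{CFM,CM} for $p<2$.

\begin{theorem}\label{partial}
Under {\rm(H1)--(H4)}, no Lebesgue point of $Du$ belongs to $\Sigma$.
\end{theorem}

\section{Estimates away from the boundary}

In this section $Q=Q_r(x)\Subset\Omega$ and $r\le1$. We write
\[
A=(Du)_Q,\qquad w(z)=u(z)-(u)_Q-A(z-x),\qquad\Phi=\Phi_{|A|}.
\]
Conditions (H1) and (H2) are used only for this matrix $A$. We begin with Evans' inequality, and include the proof because its constant must not depend on $A$.

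\begin{lemma}[Caccioppoli]\label{cacc}
We have
\[
\fint_{Q_{r/2}(x)}\Phi(|Dw|)\le c\fint_Q\Phi\Big(\frac{|w|}r\Big)+cR(x,r).
\]
\end{lemma}
\begin{proof}
Let $F_0(\xi)=F(x,(u)_Q,\xi)$, and let $G$ be given by \eqref{G} with $y=(u)_Q$. All cubes below are centred at $x$. For $r/2\le\rho<\sigma\le r$ take $\zeta\in C_c^\infty(Q_\sigma)$ with $0\le\zeta\le1$, $\zeta=1$ on $Q_\rho$ and $|D\zeta|\le c/(\sigma-\rho)$. Put $\phi=\zeta w$. On $Q_\rho$ we have $D\phi=Dw$, and moreover $\int D\phi=0$. Hence (H1) gives
\begin{align*}
\frac1L\int_{Q_\rho}\Phi(|Dw|)\le\int_{Q_\sigma}G(D\phi)
&=\int_{Q_\sigma}\big(F_0(Du)-F_0(Du-D\phi)\big)\\
&\quad+\int_{Q_\sigma\setminus Q_\rho}\big(G(D\phi)-G(Dw)+G(Dw-D\phi)\big).
\end{align*}
Let $q=\max\{p,2\}$. By (H2) and \eqref{doubling}, the last integrand is at most
\[
c\,\Phi(|Dw|)+c\Big(\frac r{\sigma-\rho}\Big)^q\Phi\Big(\frac{|w|}r\Big).
\]

In the autonomous case the first integral on the right is nonpositive by \eqref{min}. Otherwise \eqref{min} bounds it by the error made in freezing the coefficients. Put $g=1+|Du|+|A|+|w|/r$. On $Q$ we have
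\[
|z-x|+|u-(u)_Q|+|\phi|\le crg,\qquad|Du-D\phi|\le\frac{crg}{\sigma-\rho}.
\]
Since $\min\{1,t\}^\alpha\le t^\gamma$, condition (H3) and Poincar\'e's inequality bound the error by
\begin{equation}\label{freeze}
c\Big(\frac r{\sigma-\rho}\Big)^p\int_Q(rg)^\gamma g^p\le c\Big(\frac r{\sigma-\rho}\Big)^p|Q|\,R(x,r).
\end{equation}

Adding $c\int_{Q_\rho}\Phi(|Dw|)$ to both sides, we arrive at
\[
\int_{Q_\rho}\Phi(|Dw|)\le\frac c{c+1}\int_{Q_\sigma}\Phi(|Dw|)+\Big(\frac r{\sigma-\rho}\Big)^q\Big(\int_Q\Phi\Big(\frac{|w|}r\Big)+|Q|R(x,r)\Big).
\]
The iteration lemma \cite[Lemma 6.1]{Gi} completes the proof.
\end{proof}

Next we show that, up to a small error, $w$ is controlled by finitely many averages of its gradient.

\begin{lemma}[Two-scale Poincar\'e]\label{poinc}
Let $\mathcal P$ be the division of $Q$ into $m^n$ congruent cubes. Then
\[
\fint_Q\Phi\Big(\frac{|w|}r\Big)\le\frac c{m^n}\sum_{P\in\mathcal P}\Phi\big(|(Dw)_P|\big)+\frac cm\fint_Q\Phi(|Dw|).
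\]
\end{lemma}
\begin{proof}
Let $h=r/m$. Suppose first that $P$ and $P'=P+khe_i$, $k\ge1$, lie in one row $\mathcal R\subset\mathcal P$ parallel to $e_i$. Then
\[
(w)_{P'}-(w)_P=\fint_P\int_0^{kh}\partial_iw(z+te_i)\,dt\,dz=h^{1-n}\int\chi\,\partial_iw.
\]
Here $0\le\chi\le1$, $\chi=1$ on the cubes strictly between $P$ and $P'$, and $\chi=0$ outside these cubes and $P\cup P'$. Therefore
\[
\frac{|(w)_{P'}-(w)_P|}r\le\frac1m\sum_{P''\in\mathcal R}|(Dw)_{P''}|+\fint_P\frac{|Dw|}m+\fint_{P'}\frac{|Dw|}m.
\]

For arbitrary $P,P'\in\mathcal P$, let $P_i$ be the cube which has its first $i$ coordinates from $P'$ and the others from $P$. Then $P_0=P$, $P_n=P'$, and $P_{i-1},P_i$ lie in a row $\mathcal R_i$ parallel to $e_i$. By \eqref{doubling} and Jensen's inequality,
\[
\Phi\Big(\frac{|(w)_{P'}-(w)_P|}r\Big)\le c\sum_{i=1}^n\frac1m\sum_{P''\in\mathcal R_i}\Phi\big(|(Dw)_{P''}|\big)+c\sum_{i=0}^n\fint_{P_i}\Phi\Big(\frac{|Dw|}m\Big).
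\]
We average over all pairs $(P,P')$. Each $P_i$ is then uniformly distributed in $\mathcal P$, and each $\mathcal R_i$ among the rows parallel to $e_i$. The mean of $(w)_{P'}$ is $(w)_Q=0$, so Jensen's inequality gives
\[
\frac1{m^n}\sum_P\Phi\Big(\frac{|(w)_P|}r\Big)\le\frac c{m^n}\sum_P\Phi\big(|(Dw)_P|\big)+c\fint_Q\Phi\Big(\frac{|Dw|}m\Big).
\]
The usual Poincar\'e inequality for convex functions, applied to $w/m$ on $P$, yields
\[
\fint_P\Phi\Big(\frac{|w-(w)_P|}r\Big)\le c\fint_P\Phi\Big(\frac{|Dw|}m\Big).
\]
We add the two estimates and use $\Phi(t/m)\le\Phi(t)/m$.
\end{proof}

Together the two lemmas give the substitute for a reverse H\"older inequality.

\begin{lemma}[Reverse inequality]\label{reverse}
There is $c_0=c_0(n,N,p,L)\ge1$ such that for every integer $m\ge1$
\[
e(x,r/2)\le c_0\Big(d_m(x,r)+\frac1me(x,r)+R(x,r)\Big).
\]
\end{lemma}
\begin{proof}
By \eqref{pyth} and \eqref{equiv}, $e(x,r/2)\le c\fint_{Q_{r/2}(x)}\Phi(|Dw|)$. Apply Lemmas \ref{cacc} and \ref{poinc}. Since $(Dw)_P=(Du)_P-A$, the two terms on the right in Lemma \ref{poinc} are comparable to $d_m(x,r)$ and $e(x,r)/m$, by \eqref{equiv}.
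\end{proof}

\section{Estimates near the boundary}

This section is needed only for the global part of Theorem \ref{diff}. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$, and write $\Omega(r)=\{x\in\Omega:d(x)<r\}$. The set $\R^n\setminus\Omega$ is uniformly $p$-thick if for some $b>0$
\[
\operatorname{cap}_p\big(\overline B_\rho(x)\setminus\Omega,B_{2\rho}(x)\big)\ge b\operatorname{cap}_p\big(\overline B_\rho(x),B_{2\rho}(x)\big)
\]
for all $x\notin\Omega$ and $\rho>0$. By a theorem of Lewis \cite{L}, this implies Hardy's inequality
\begin{equation}\label{hardy}
\int_\Omega\frac{|\phi|^p}{d^p}\le C\int_\Omega|D\phi|^p,\qquad\phi\in W^{1,p}_0(\Omega;\R^N).
\end{equation}

\begin{lemma}[Energy in a boundary layer]\label{layer}
Assume that $F\ge L^{-1}|\xi|^p$, that $\R^n\setminus\Omega$ is uniformly $p$-thick, and that $|\Omega(r)|\le Cr^{\beta_0}$ for some $\beta_0>0$. Let $u-\eta\in W^{1,p}_0(\Omega;\R^N)$, where $\eta\in W^{1,q}(\Omega;\R^N)$ and $q>p$. Then there is $\beta>0$ such that
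\[
\int_{\Omega(r)}(1+|Du|)^p\le Cr^\beta,\qquad0<r\le1.
\]
\end{lemma}
\begin{proof}
Put $v=u-\eta$ and $T(r)=\int_{\Omega(r)}(|Dv|^p+|v|^p/d^p)$, which is finite by \eqref{hardy}. H\"older's inequality gives $\int_{\Omega(2r)}(1+|D\eta|)^p\le Cr^{\beta_1}$ with $\beta_1=\beta_0(1-p/q)$. Let $\zeta=\min\{1,(2-d/r)_+\}$. We compare $u$ with $u-\zeta v=\eta+(1-\zeta)v$, which agrees with $u$ outside $\Omega(2r)$. The bounds on $F$ yield
\[
\int_{\Omega(2r)}|Dv|^p\le C\big(T(2r)-T(r)\big)+Cr^{\beta_1}.
\]
Applying \eqref{hardy} to $\zeta v$, we find
\[
\int_{\Omega(r)}\frac{|v|^p}{d^p}\le C\int_{\Omega(2r)}|Dv|^p+C\big(T(2r)-T(r)\big).
\]
Thus $T(r)\le\frac C{C+1}T(2r)+Cr^{\beta_1}$. Iteration gives $T(r)\le Cr^\beta$ for some $0<\beta<\beta_1$, and the claim follows.
\end{proof}

\section{Global higher differentiability}

We now show that the reverse inequality improves itself. The next theorem plays the role of Gehring's lemma. We state it for an arbitrary set $S$, because it will also be applied to subsets of $\Sigma$.

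\begin{theorem}[Self-improvement]\label{self}
There is $\delta_0=\delta_0(n,N,p,L)\in(0,1)$ with the following property. Put $\delta=\delta_0$ in the autonomous case and $\delta=\frac12\min\{\delta_0,\gamma\}$ otherwise. Let $S_{2r_0}\Subset\Omega$, $r_0\le1$, and
\[
E(r)=\int_{S_r}e(y,r)\,dy.
\]
Then for $0<r\le r_0$
\[
E(r)\le c\Big(\frac r{r_0}\Big)^{\delta_0}\int_{S_{2r_0}}(1+|Du|)^p+C\Big(\frac r{r_0}\Big)^\delta r_0^\gamma\int_{S_{2r_0}}(1+|Du|)^{p+\gamma},
\]
where $C=C(n,N,p,L,\alpha)$. Conditions {\rm(H1)} and {\rm(H2)} are needed only for the matrices $(Du)_{y,r}$ with $y\in S_r$ and $r\le r_0$.
\end{theorem}
\begin{proof}
Fix an even integer $m\ge2c_0$, and let $I=\int_{S_{2r_0}}(1+|Du|)^{p+\gamma}$. For every $z\in Q_r(0)$ we have $S_{r/m}\subset S_r+z$, and therefore
\[
\int_{S_r}e(y+z,r/m)\,dy\ge E(r/m).
\]
We combine this with \eqref{split} twice. Dividing $Q_r(y)$ into $m^n$ cubes gives
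\[
\int_{S_r}d_m(y,r)\,dy\le E(r)-E(r/m).
\]
Dividing $Q_{r/2}(y)$ into $(m/2)^n$ cubes, and using $d_{m/2}\ge0$, gives
\[
\int_{S_r}e(y,r/2)\,dy\ge E(r/m).
\]
By Fubini's theorem, $\int_{S_r}R(y,r)\,dy\le r^\gamma I$. Integrating Lemma \ref{reverse} over $S_r$, we thus obtain
\[
E(r/m)\le c_0\big(E(r)-E(r/m)\big)+\tfrac12E(r)+c_0r^\gamma I.
\]
We add $c_0E(r/m)$ to both sides and divide by $c_0+1$. This gives
\[
E(r/m)\le m^{-\delta_0}E(r)+r^\gamma I,\qquad\text{where }\ m^{-\delta_0}=\frac{c_0+1/2}{c_0+1}.
\]
Given $r\le r_0$, choose $k\ge0$ with $r_1=m^kr\in(r_0/m,r_0]$. After $k$ steps,
\[
E(r)\le m^{-k\delta_0}E(r_1)+k\,m^{-(k-1)\min\{\delta_0,\gamma\}}r_0^\gamma I.
\]
Since $e\le H$, Fubini's theorem gives $E(r_1)\le\int_{S_{2r_0}}(1+|Du|)^p$, and the estimate follows.
\end{proof}

\begin{theorem}[Higher differentiability]\label{diff}
Assume {\rm(H1)--(H3)}, with any $\mu\in[0,1]$. Then
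\[
V(Du)\in W^{s,2}_{\loc}(\Omega)\qquad\text{for every }0<s<\delta/2.
\]
Under the additional assumptions of Lemma \ref{layer}, the extension of $V(Du)$ by zero belongs to $W^{s,2}(\R^n)$ for some $s>0$.
\end{theorem}
\begin{proof}
Write $f=V(Du)$, extended by zero. Let $S$ be compact with $S_{2r_0}\Subset\Omega$, and let $r=4|h|\le r_0$. If $x\in S$ and $y\in Q_{r/2}(x)$, then $y\in S_r$, and both $x$ and $x+h$ lie in $Q_r(y)$. We insert $V((Du)_{y,r})$ between $f(x+h)$ and $f(x)$, average over $y$, and integrate over $x$. By Fubini's theorem and \eqref{equiv},
\begin{equation}\label{quot}
\int_S|f(x+h)-f(x)|^2\,dx\le c\,E(4|h|).
\end{equation}
By Theorem \ref{self} this is at most $C|h|^\delta$. Multiplying by $|h|^{-n-2s}$ and integrating in $h$ proves the first claim.

For the second claim take $S=\Omega\setminus\Omega(\rho)$ and $r_0=\rho/(4\sqrt n)$, where $\rho\le1$. Then $d\ge\rho/2$ on $S_{2r_0}$. We cover this set by cubes of side comparable to $\rho$, whose doubles lie in $\Omega$ and have bounded overlap. By \eqref{gehring},
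\[
\int_{S_{2r_0}}(1+|Du|)^{p+\gamma}\le C\rho^{-n\gamma/p}\le C\rho^{-n}.
\]
So the integral in \eqref{quot} is at most $C|h|^\delta\rho^{-n-1}$, with $C$ independent of $\rho$. If $x\notin S$, then neither $x$ nor $x+h$ belongs to $\Omega\setminus\Omega(2\rho)$. Lemma \ref{layer} now gives
\[
\int_{\R^n}|f(x+h)-f(x)|^2\,dx\le C|h|^\delta\rho^{-n-1}+C\rho^\beta.
\]
For small $|h|$ we may choose $\rho=|h|^{\delta/(2n+2)}$, and the right side is then bounded by a positive power of $|h|$.
\end{proof}

\section{The singular set}

We can now prove the main result.

\begin{theorem}[Dimension of the singular set]\label{main}
Assume {\rm(H1)--(H3)}, and let $\delta>0$ be as in Theorem \ref{self}. Then the set of points of $\Omega$ which are not Lebesgue points of $Du$ has Hausdorff dimension at most $n-\delta$. If {\rm(H4)} also holds, then
\[
\dim\Sigma\le n-\delta.
\]
\end{theorem}
\begin{proof}
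It suffices to consider points in a set $S\Subset\Omega$. By Theorem \ref{self}, $E(r)\le Cr^\delta$ for small $r$. Fix $\eps\in(0,\delta)$, let $r_k=2^{-k}$, and for large $k$ put
\[
Z_k=\{x\in S:e(x,r_k)>r_k^\eps\}.
\]
Take a maximal $r_k$-separated subset $\{x_i\}$ of $Z_k$. The cubes $Q_{r_k}(x_i)$ are disjoint and lie in $S_{2r_k}$. For $y$ in such a cube, \eqref{mono} gives $e(y,2r_k)\ge2^{-n}r_k^\eps$. Hence there are at most $Cr_k^{\delta-\eps-n}$ points $x_i$.

The cubes $Q_{2r_k}(x_i)$ cover $Z_k$. It follows that $\limsup_kZ_k$ has zero $t$-dimensional Hausdorff measure for every $t>n-\delta+\eps$. By Lemma \ref{leb}, all other points of $S$ are Lebesgue points. Letting $\eps\to0$ proves the first claim, and the second follows from Theorem \ref{partial}.
\end{proof}

\begin{remark}\label{uncontrolled}
Let $F=F(\xi)$ be of class $C^2$, let $|F|\le L(1+|\xi|^p)$, and make no assumption on the growth of $D^2F$. Assume (H1) with $\mu=1$ or, if $p\ge2$, only that $\int G(D\phi)\ge L^{-1}\int(|D\phi|^2+|D\phi|^p)$. Theorem \ref{partial} remains true in this setting \cite{AF,CFM}. Moreover, (H1) and (H2) hold for $A$ in any bounded set, with a constant depending on that set.

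Let $S$ consist of the points $x$ with $Q_\rho(x)\subset\Omega$ and $(|Du|)_{x,r}\le M$ for all $r\le\rho$. Then $|(Du)_{y,r}|\le3^nM$ for $y\in S_r$ and $r\le\rho/3$. So Theorem \ref{self} and the proof above apply to $S$. Letting $\rho\to0$, we obtain
\[
\dim\Big\{x\in\Sigma:\limsup_{r\to0}(|Du|)_{x,r}<M\Big\}\le n-\delta(F,M)<n.
\]
We do not know whether all of $\Sigma$ has dimension less than $n$ in this setting.
\end{remark}

It remains to remove the dependence on $\alpha$. For the rest of the paper we are in the non-autonomous case, and besides (H1)--(H4) we assume the following.
\begin{itemize}
\item[(H5)] There is a nondecreasing $\omega$ with $\omega(0+)=0$ such that for $|\xi|\le(1+|A|)/2$
\[
|D_\xi^2F(x,y,A+\xi)-D^2_\xi F(x,y,A)|\le(1+|A|)^{p-2}\,\omega\Big(\frac{|\xi|}{1+|A|}\Big).
\]
\end{itemize}
This holds, for example, if $|D_\xi^3F|\le L(1+|\xi|)^{p-3}$. Put
\[
a(x,r)=1+|(Du)_{x,r}|,\qquad\bar e(x,r)=\frac{e(x,r)}{a(x,r)^p}.
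\]
Then $a^p\le H\le c(a^p+e)$, and $\Phi_{|A|}((1+|A|)t)=(1+|A|)^p\Phi_0(t)$. We need a regularity criterion whose threshold does not depend on the size of the gradient. The proof is the blow-up argument of \cite{E}, with the excess normalized as in \cite{FM}.

\begin{lemma}[Small excess]\label{small}
There is $\eps_0>0$ such that $x\notin\Sigma$ whenever $Q_r(x)\subset\Omega$, $\bar e(x,r)\le\eps_0$ and $ra(x,r)\le\eps_0$.
\end{lemma}
\begin{proof}
By \eqref{mono} and \eqref{equiv}, if $\tau\in(0,1)$ and $\bar e(x,r)$ is small in terms of $\tau$, then
\begin{equation}\label{drift}
|a(x,\tau r)-a(x,r)|\le C_\tau\,a(x,r)\,\bar e(x,r)^{1/2}.
\end{equation}
We claim that there are $\tau\le1/8$, $\eps_1>0$ and $C_1$ such that for $r\le1$
\begin{equation}\label{decay}
\bar e(x,r)\le\eps_1\quad\Longrightarrow\quad\bar e(x,\tau r)\le\tfrac12\bar e(x,r)+C_1\big(ra(x,r)\big)^\gamma.
\end{equation}

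The claim implies the lemma. Indeed, decrease $\eps_1$ so that \eqref{drift} gives $a(x,\tau r)\le2a(x,r)$. Choose $\eps_0\le\min\{\eps_1,1\}$ with $C_1\eps_0^\gamma\le\eps_1/2$. By induction, \eqref{decay} applies at all radii $\tau^kr$, and both $\tau^kra(x,\tau^kr)$ and $\bar e(x,\tau^kr)$ decay geometrically. By \eqref{drift}, $a(x,\tau^kr)$ is bounded. Now Lemma \ref{leb} and Theorem \ref{partial} show that $x\notin\Sigma$.

Suppose that the claim fails for a given $\tau\le1/8$. Then there are cubes $Q_{r_j}(x_j)$ for which, with $a_j=a(x_j,r_j)$,
\[
\lambda_j^2:=\bar e(x_j,r_j)\to0,\qquad\bar e(x_j,\tau r_j)>\tfrac12\lambda_j^2+j(r_ja_j)^\gamma.
\]
By \eqref{mono} and \eqref{drift} we have $\lambda_j>0$, $a(x_j,\tau r_j)/a_j\to1$ and $(r_ja_j)^\gamma=o(\lambda_j^2)$. Since $H(x_j,r_j)\le ca_j^p$, estimate \eqref{gehring} gives
\begin{equation}\label{Rsmall}
R(x_j,r_j/2)+R(x_j,2\tau r_j)=o(a_j^p\lambda_j^2).
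\end{equation}
Let $A_j=(Du)_{x_j,r_j}$, and on $Q_1=Q_1(0)$ define
\[
w_j(z)=\frac{u(x_j+r_jz)-(u)_{x_j,r_j}-r_jA_jz}{r_ja_j\lambda_j}.
\]
Then $\int_{Q_1}\Phi_0(\lambda_j|Dw_j|)\le c\lambda_j^2$. So a subsequence converges weakly in $W^{1,\min\{p,2\}}(Q_1)$ to a map $w$ of norm at most $c$.

Let $G_j(\xi)=a_j^{-p}G(a_j\xi)$, where $G$ is given by \eqref{G} at $(x_j,(u)_{x_j,r_j/2},A_j)$. By (H4) we may assume that $\mathcal A_j=D^2G_j(0)$ converges to some $\mathcal A$ with $|\mathcal A|\le L$. By (H1), $\mathcal A$ satisfies the Legendre--Hadamard condition with constant $1/L$. Condition (H4) also gives $|DG_j(\xi)|\le c(1+|\xi|)^{p-1}$. Using this for $|\xi|>\eps$ and (H5) for $|\xi|\le\eps\le1/2$, we get
\begin{equation}\label{lin}
|DG_j(\xi)-\mathcal A_j\xi|\le\omega(\eps)|\xi|+C_\eps\Phi_0(|\xi|).
\end{equation}
Let $\phi\in C_c^\infty(Q_{1/2}(0);\R^N)$, and test \eqref{min} with $r_ja_j\lambda_j\phi((\cdot-x_j)/r_j)$. As in \eqref{freeze}, the mean of the freezing error is at most $C_\phi(R(x_j,r_j/2)+(r_ja_j)^\gamma a_j^p)$, which is $o(a_j^p\lambda_j^2)$. Hence
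\[
\int_0^1\!\!\int_{Q_1}\lambda_j^{-1}DG_j\big(\lambda_j(Dw_j+tD\phi)\big)\cdot D\phi\,dz\,dt\ge-o(1).
\]
By \eqref{lin}, replacing $DG_j$ by the linear map $\mathcal A_j$ changes the left side by at most $C_\phi(\omega(\eps)+C_\eps\lambda_j)$. Letting $j\to\infty$ and then $\eps\to0$, we find $\int\mathcal A(Dw+\frac12D\phi)\cdot D\phi\ge0$. Since $\phi$ can be multiplied by any real number, $\operatorname{div}\mathcal ADw=0$ in $Q_{1/2}(0)$. The interior estimates for elliptic systems with constant coefficients give $|D^2w|\le c$ in $Q_{1/4}(0)$.

For fixed $m$, the quantity $d_m(x_j,2\tau r_j)$ involves only finitely many averages of $Dw_j$, and these converge. So \eqref{equiv} shows that
\[
\limsup_{j\to\infty}\frac{d_m(x_j,2\tau r_j)}{a_j^p\lambda_j^2}\le c\tau^2.
\]
We apply Lemma \ref{reverse} on $Q_{2\tau r_j}(x_j)$, divide by $a_j^p\lambda_j^2$, and use \eqref{mono} and \eqref{Rsmall}. In the limit, $\frac12\le c\tau^2+c\tau^{-n}/m$. Letting $m\to\infty$ gives a contradiction if $\tau$ is small.
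\end{proof}

Thus at most singular points the excess is comparable to the full energy at every small scale. At such points the error caused by the coefficients is negligible, however small $\alpha$ is.

\begin{theorem}[Independence of the H\"older exponent]\label{indep}
Assume {\rm(H1)--(H5)}. Then
\[
\dim\Sigma\le n-\delta_0,
\]
where $\delta_0=\delta_0(n,N,p,L)$. If $F$ is strongly convex in $\xi$, in the sense that $G(\xi)\ge L^{-1}\Phi_{|A|}(|\xi|)$ for all $(x,y,A)$ and $\xi$, then
\[
\dim\Sigma\le n-\min\{2,p\}.
\]
\end{theorem}
\begin{proof}
Let $\kappa=\delta_0$ in the first case and $\kappa=\min\{2,p\}$ in the second. The set
\[
\Sigma'=\Big\{x:\limsup_{r\to0}r^pH(x,r)>0\Big\}
\]
is empty if $p\ge n$, and otherwise has dimension at most $n-p$, by the standard density estimate for $L^1$ functions \cite[Chapter 2]{Gi}. So it suffices to treat $\Sigma\setminus\Sigma'$.

At a point of this set $ra(x,r)\to0$. By Lemma \ref{small}, $\bar e(x,r)>\eps_0$ for all small $r$, and hence $H(x,r)\le C_2e(x,r)$ with $C_2=c(1+1/\eps_0)$. For $\eps,\rho\in(0,1)$, let $S$ be the set of $x\in\Sigma$ such that $Q_\rho(x)\subset\Omega$ and
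\[
H(x,r)\le C_2e(x,r),\qquad r^pH(x,r)\le\eps\qquad\text{for all }r\le\rho.
\]
For each fixed $\eps$, countably many of these sets cover $\Sigma\setminus\Sigma'$. Put
\[
J(t)=\int_{S_t}(1+|Du|)^p.
\]
We claim that for $r\le\rho/24$ and $0<\theta<1$
\begin{equation}\label{two}
J(\theta r/5)\le CE(\theta r)\le C'\big(\theta^\kappa+\eps^{\gamma/p}\big)J(12r),
\end{equation}
with constants independent of $\theta$, $\eps$, $\rho$ and $r$.

For the first inequality let $t=\theta r/5$, and let $\{x_i\}$ be a maximal $t$-separated subset of $S$. The cubes $Q_{4t}(x_i)$ cover $S_t$, while the cubes $Q_t(x_i)$ are disjoint and lie in $S_{5t}$. By \eqref{mono},
\[
J(t)\le C_2(4t)^n\sum_ie(x_i,4t)\le C\sum_i\int_{Q_t(x_i)}e(y,5t)\,dy\le CE(5t).
\]

For the second inequality let $\{x_i\}$ be a maximal $r$-separated subset of $S$. The cubes $Q_{24r}(x_i)$ lie in $S_{12r}$ and have bounded overlap, so \eqref{gehring} gives
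\begin{equation}\label{Rsum}
\sum_ir^nR(x_i,12r)\le c\,\eps^{\gamma/p}J(12r).
\end{equation}
The cubes $Q_{12r}(x_i)$ cover $S_{2r}$. In the first case, the claim therefore follows from Theorem \ref{self} with $r_0=r$.

In the convex case, let $Q=Q_{12r}(x_i)$ and $F_0=F(x_i,(u)_Q,\cdot)$. Let $v$ minimize $\int_QF_0(Dv)$ in $u+W^{1,p}_0(Q;\R^N)$. After decreasing $\gamma_0$ if necessary, we have the classical estimates
\[
\int_Q(1+|Dv|)^{p+\gamma}\le c\int_Q(1+|Du|)^{p+\gamma},\qquad
r^2\int_{Q_{6r}(x_i)}|D(V(Dv))|^2\le c\int_Q(1+|Du|)^p,
\]
see \cite[Chapters 6 and 8]{Gi} and \cite{DE}. Strong convexity and the Euler--Lagrange system of $v$ give the first inequality in
\[
\int_Q|V(Du)-V(Dv)|^2\le c\int_Q\big(F_0(Du)-F_0(Dv)\big)\le c\,r^nR(x_i,12r).
\]
The second follows by comparing $u$ with $v$ in \eqref{min}, and estimating the freezing error by (H3) and Poincar\'e's inequality as in \eqref{freeze}.

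If $y\in Q_{4r}(x_i)$, then $Q_{\theta r}(y)\subset Q_{6r}(x_i)$. By \eqref{pyth}, \eqref{equiv} and Poincar\'e's inequality for $V(Dv)$,
\[
e(y,\theta r)\le c\fint_{Q_{\theta r}(y)}\Big(|V(Du)-V(Dv)|^2+\theta^2r^2|D(V(Dv))|^2\Big).
\]
The cubes $Q_{4r}(x_i)$ cover $S_{\theta r}$. Integrating in $y$, summing over $i$ and using \eqref{Rsum}, we get $E(\theta r)\le c(\theta^2+\eps^{\gamma/p})J(12r)$. This proves \eqref{two}.

Finally let $0<\kappa'<\kappa$. Choose $\theta$ with $2C'\theta^\kappa\le(\theta/60)^{\kappa'}$, and then $\eps$ with $\eps^{\gamma/p}=\theta^\kappa$. By \eqref{two},
\[
J(\theta t/60)\le(\theta/60)^{\kappa'}J(t),\qquad t\le\rho/2.
\]
Iteration gives $|S_t|\le J(t)\le Ct^{\kappa'}$ for small $t$, and so $\dim S\le n-\kappa'$. Hence $\dim(\Sigma\setminus\Sigma')\le n-\kappa'$, and we let $\kappa'\to\kappa$.
\end{proof}

\end{document}
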